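\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\on}{\operatorname}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CC}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\db}{\bar\partial}

\begin{document}

\title[Accessory parameters and Lagrangian subvarieties]{Accessory parameters and Lagrangian subvarieties of character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the existence problem for accessory parameters on a closed complex curve, for all algebraic Lagrangian conditions on the monodromy. If $\Lambda$ is an algebraic Lagrangian subvariety of the character variety of a simple group, then the opers with monodromy in $\Lambda$ are Zariski dense among all opers. The same holds for the connections on any fixed bundle which admits an irreducible connection. This applies to the fibres of integrable systems and to the extension varieties of hyperbolic $3$-manifolds.
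\end{abstract}

\maketitle

\section*{Introduction}

A linear differential equation on a fixed Riemann surface depends on half as many parameters as its monodromy. For a simple group $G$ and a closed curve $\Sigma$ of genus $g\geq2$, the opers form an affine space of dimension $N=(g-1)\dim G$, whose coordinates are called accessory parameters, while the character variety has dimension $2N$. The accessory parameter problem, which goes back to Klein and Poincar\'e (see \cite{Kl}), asks whether $N$ given conditions on the monodromy can be satisfied. The algebraic conditions which arise in geometry and physics are usually Lagrangian. One may prescribe the traces along a pants decomposition, as in the quantization conditions of \cite{NRS}, or require the monodromy to extend over a $3$-manifold.

If the complex structure may vary, the monodromies of $SL_2$-opers are known (\cite{GKM}). On a fixed curve, solutions have been obtained for particular conditions, by uniformization or grafting (see \cite{Ta}). Dumas proved that $SL_2$-opers meet the extension variety of a $3$-manifold in a discrete set (\cite{Du}). For connections on a fixed stable bundle, the case of a handlebody was raised in \cite{Fl}, and local existence near unitary representations was proved in \cite{Fl,CFF}. We know of no existence theorem for a general Lagrangian condition, even for $SL_2$. The monodromy map is transcendental, so a dimension count gives nothing. The question is a nonabelian counterpart of the solvability problem for exponential equations (\cite{Zi,BM}).

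For prounipotent groups, connections with half of their periods prescribed were constructed by Enriquez, in his proof of the formality of surface braid groups (\cite{En}). He fixes the bundle in advance and cuts the curve into a planar domain over which it is trivial. Stokes' formula on this domain turns the automorphy factors into global identities, which are then used degree by degree.

In this paper we work with simple groups, also on a cut curve, and prove that every algebraic Lagrangian condition has a Zariski dense set of solutions. Sections 1 and 2 recall the moduli spaces involved. The main results (Theorems \ref{thm:main} and \ref{thm:conn}) and two applications are in Section 3. Section 4 introduces a connection on the determinant line bundle and reduces Theorem \ref{thm:conn} to Theorem \ref{thm:main}. In Section 5 we estimate its parallel transport by Stokes' formula on the cut curve, after splitting the automorphy factors into triangular pieces. This gives a K\"ahler potential on any algebraic Lagrangian $\Lambda$, asymptotic to the area of the spectral curve. Section 6 shows that $\Lambda$ accumulates at infinity on general Hitchin fibres. Section 7 completes the proof, using a local result in complex analysis which is established in Section 8.

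The determinant connection is classical (\cite{RSW}). Its use for extending a frame across a degeneration, as in Section 4, is due to Hu (\cite{Hu}). The functional $I$ of Section 5 is the Wess--Zumino--Witten action in triangular coordinates (\cite{Ga}); such an action serves as a K\"ahler potential in genus $0$ in \cite{MT}. Section 8 uses the length--area method of Ahlfors.

\section{Character varieties}

Let $\Sigma$ be a closed connected complex curve of genus $g\geq2$, let $x_0\in\Sigma$ and $\pi:=\pi_1(\Sigma,x_0)$. Let $G\subset SL_r(\CC)$ be a simple, simply connected group, and $N:=(g-1)\dim G$. Set $\tilde X:=\on{Hom}(\pi,G)\subset G^{2g}$ and $X:=\tilde X/\!/G$. These varieties are irreducible (\cite{Li}). We write $|\rho|$ for the Euclidean norm of the $2g$ matrices which define $\rho\in\tilde X$.

A representation is {\em irreducible} if its image lies in no proper parabolic subgroup. It is {\em good} if moreover its centralizer is the centre of $G$; for $SL_r$ the two notions agree. Irreducible representations have closed orbits and finite stabilizers, and $\tilde X$ is smooth of dimension $2N+\dim G$ at these points (\cite{Sik}). The good classes form a manifold of dimension $2N$, with Goldman's symplectic form $(u,v)\mapsto\int_\Sigma\tr(u\wedge v)$ (\cite{Go}).

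An {\em algebraic Lagrangian} is a closed irreducible subvariety $\Lambda\subset X$ of dimension $N$ which contains a good class, and on a dense open subset of which this form vanishes.

Below, $R$ is a large real parameter, and $C,c$ are positive constants independent of $R$. We set $dd^c=\frac i{2\pi}\partial\db$. A function on a complex space is called pluriharmonic if it is continuous and harmonic along holomorphic discs. We use standard semialgebraic geometry (\cite{BCR}): semialgebraic choice, Hardt triviality, the \L ojasiewicz inequality, and the fact that a positive semialgebraic function of $Y$ lies between $Y^{-C}$ and $Y^C$ for large $Y$.

\section{$\lambda$-connections and the Hitchin map}

Let $T$ be the variety of semistable $\lambda$-connections $(P,\lambda,D)$ on $G$-bundles, framed at $x_0$, and let $M:=T/\!/G$. Denote by $T_\lambda,M_\lambda$ the fibres over $\lambda\in\CC$. The group $\CC^\times$ acts by scaling $(\lambda,D)$. Let $E$ be the vector bundle of rank $r$ associated with $P$, and $\cL:=\det R\Gamma(\Sigma,E)^{-1}$. We use the following facts.

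(H1) $T$ and $M$ are quasiprojective, $T$ carries a universal family, and $T\to M$ is a good quotient. Monodromy gives analytic isomorphisms $T_1\simeq\tilde X$ and $M_1\simeq X$ (\cite{Si1,Si2}). As for any good quotient, compact subsets of $M$ are covered by compact subsets of $T$, and germs of arcs lift after a ramified base change.

(H2) The Hitchin map $\chi:M_0\to B\simeq\CC^N$ is proper, and is equivariant for an action on $B$ with positive weights. The fibres of $T_0\to B$ have dimension $N+\dim G$ (\cite{Fa,Gi}). For $x\in M$, the point $t\cdot x$ has a limit in $\chi^{-1}(0)$ as $t\to0$ (\cite{Si2}, \S10).

(H3) Over a dense open subset $B^\circ\subset B$, the cameral covers are smooth, and the fibres of $\chi$ are connected and consist of stable pairs with only central automorphisms (\cite{Fa,DP}). Along these fibres, both $\chi$ and $\lambda:M\to\CC$ are smooth.

(H4) For some $k>0$, there are invariant sections $s_0,\ldots,s_n$ of $\cL^k$ on $T$, without common zero, which embed $M$ in $\mathbb P^n$. Indeed, the polarization of \cite{Si1}, I, \S4 is built from the lines $\det H^0(E(m))$, and is a positive power of $\cL$ when $\det E$ is trivialized. It remains ample for $G$, since $T$ is closed in the corresponding variety for $SL_r$.

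Let $\omega$ be $1/k$ times the Fubini--Study form on $M$. We denote by
$$j_R:\tilde X\stackrel\sim\to T_{1/R},\qquad j_R:X\simeq M_1\stackrel\sim\to M_{1/R}$$
the maps $(P,\nabla)\mapsto(P,1/R,\nabla/R)$. We use the same symbol for their composites with maps into $\tilde X$, $X$ or $M_1$.

If $\varphi$ is an $\on{End}E$-valued $(1,0)$-form with eigenvalues $\mu_1,\ldots,\mu_r$, set
$$\cE(\varphi):=\frac1{4\pi}\int_\Sigma\sum_j|\mu_j|^2,\qquad\text{where }|\mu|^2:=i\mu\wedge\bar\mu .$$
For a Higgs field, this depends only on its image $b\in B$; call it $e(b)$. The function $e$ is continuous, homogeneous and positive outside $0$, hence proper.

\begin{lemma}\label{lem:e}
The function $e$ is smooth and strictly plurisubharmonic on $B^\circ$.
\end{lemma}

{\em Proof.} It is the fibre integral of a smooth form over the family of cameral covers, so it is smooth. For each point of $\Sigma$, the integrand is plurisubharmonic in $b$. Over a small disc where the cover is unramified, the $\mu_j$ depend holomorphically on $b$. This disc contributes $\frac1{4\pi}\int\sum|\dot\mu_j|^2$ to the Levi form in the direction $\dot b$. If this vanishes, then $\dot b$ vanishes on the disc, so $\dot b=0$. \hfill\qed\medskip

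\section{The main results}

\begin{theorem}\label{thm:main}
Let $\Lambda\subset X$ be an algebraic Lagrangian. Let $V$ be a normal irreducible variety of dimension $N$, with a finite morphism to $M_1$. Assume that $V$ carries $N$ algebraically independent regular functions. Then the points of $V$ with monodromy in $\Lambda$ are Zariski dense in $V$.
\end{theorem}

This applies, for instance, to the normalization of any closed irreducible affine subvariety of $M_1$ of dimension $N$.

For a $G$-bundle $P$, let $\on{Conn}(P)$ be the affine space of its holomorphic connections. Once a theta characteristic is fixed, the $G$-opers form an $N$-dimensional affine space of irreducible, pairwise nonisomorphic connections on a single bundle (\cite{BD}). For $SL_2$, they are the projective structures on $\Sigma$.

\begin{theorem}\label{thm:conn}
Let $\Lambda\subset X$ be an algebraic Lagrangian. Let $\mathcal A$ be either the space of $G$-opers, or $\on{Conn}(P)$ for a bundle $P$ which admits an irreducible connection. Then the points of $\mathcal A$ with monodromy in $\Lambda$ are Zariski dense in $\mathcal A$.
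\end{theorem}

No genericity is required of $\Sigma$, $\Lambda$ or $P$. In the two corollaries, $\mathcal A$ is as in Theorem \ref{thm:conn}.

\begin{corollary}
Let $F=(F_1,\ldots,F_N)$ be algebraically independent, Poisson commuting regular functions on $X$, and let $\rho_0$ be a good representation. Then the solutions of $F=F(\rho_0)$ are Zariski dense in $\mathcal A$.

In particular, given a pants decomposition and an irreducible $\rho_0:\pi\to SL_2(\CC)$, infinitely many projective structures on $\Sigma$ have the same traces as $\rho_0$ along the $3g-3$ curves.
\end{corollary}

{\em Proof.} We work in the good locus, where the general fibres of $F$ are Lagrangian. Choose an irreducible curve through $\rho_0$ which meets these fibres and on which $F$ is not constant. Let $S$ be the closure of its image, and $Y$ a component of $F^{-1}(S)$ containing the curve. Then $\dim Y=N+1$, so the fibre of $Y$ over $F(\rho_0)$ has a component $Y_0$ of dimension $N$. On the normalization of $Y$, near a general point over $Y_0$, the fibres are the level sets of a coordinate. By continuity, the symplectic form vanishes on $Y_0$. Apply Theorem \ref{thm:conn} to its closure. The traces along a pants decomposition are independent and commute (\cite{Go}). \hfill\qed\medskip

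If $Y$ is a compact oriented $3$-manifold with boundary $\Sigma$, its {\em extension variety} is the Zariski closure in $X$ of the set of classes which extend to $\pi_1(Y)$.

\begin{corollary}
Let $G=SL_r$, and assume that the interior of $Y$ admits a convex cocompact hyperbolic metric. For any complex structure on $\partial Y$, the extension variety meets $\mathcal A$ in a Zariski dense subset of $\mathcal A$. In particular, the discrete set of \cite{Du} is infinite.
\end{corollary}

{\em Proof.} Compose a lift of the holonomy with $\on{Sym}^{r-1}$. By \cite{MP}, this gives a smooth point of the character variety of $Y$, at which $H^1(Y,\mathfrak{sl}_r)\to H^1(\Sigma,\mathfrak{sl}_r)$ is injective with image of dimension $N$. Its restriction to $\pi$ is irreducible, as the boundary group is nonelementary. The image of the restriction map is isotropic by Stokes' formula. So the extension variety contains an algebraic Lagrangian. \hfill\qed\medskip

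\section{The determinant connection}

Consider a holomorphic family of flat $SL_r$-bundles on $\Sigma$, over a complex manifold $U$. Equip it with a smooth Hermitian metric $h$; metrics on bundles will always have determinant $1$. Let $\|\cdot\|_Q$ be the Quillen metric on $\cL$, relative to a fixed metric on $\Sigma$. In local flat frames which depend holomorphically on the parameters, $h$ is a matrix. With $d=\partial+\db$ taken along $\Sigma$, and $\tau$ a coordinate on $U$, set
$$\theta:=h^{-1}dh=\theta'+\theta'',\qquad a=a_\tau:=h^{-1}\partial_\tau h ,$$
where $\theta'$ has type $(1,0)$. A change of frame $m$ acts by
\begin{equation}\label{eq:frame}
h\mapsto m^*hm,\qquad\theta\mapsto m^{-1}\theta m,\qquad a\mapsto m^{-1}am+m^{-1}\partial_\tau m .
\end{equation}
So $\theta$, $da$ and $\partial_{\bar\tau}a$ are globally defined. One has
\begin{equation}\label{eq:MC}
d\theta=-\theta^2,\qquad\partial_\tau\theta+[a,\theta]=da .
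\end{equation}
Define a $(1,0)$-form $\alpha$ on $U$ by $\alpha_\tau:=\frac i{2\pi}\int_\Sigma\tr(\theta'\wedge\db a_\tau)$.

\begin{lemma}\label{lem:det}
Let $\nabla^Q$ be the Chern connection of $\|\cdot\|_Q$. Then $\nabla^{\cL}:=\nabla^Q+\alpha$ is a holomorphic connection on $\cL$, independent of $h$. Its curvature is $\frac i{2\pi}$ times the Goldman form.
\end{lemma}

{\em Proof.} First let $U$ be a disc. The Chern connection on $\Sigma\times U$ has matrix $\theta'+a\,d\tau$. If $\Theta$ is its curvature, then $c_1(\cL,\|\cdot\|_Q)=\frac1{8\pi^2}\int_\Sigma\tr\Theta^2$ by \cite{BGS}. Write $\theta'=\theta_zdz$. Expanding and integrating by parts,
$$\int_\Sigma\tr\Theta^2=2\Big(\int_\Sigma\tr(\partial_{\bar z}\theta_z\,\partial_{\bar\tau}a-\partial_{\bar\tau}\theta_z\,\partial_{\bar z}a)\,dz\wedge d\bar z\Big)d\tau\wedge d\bar\tau=4\pi i\,\partial_{\bar\tau}\alpha_\tau\,d\tau\wedge d\bar\tau .$$
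So the connection form $\partial_\tau\log\|\sigma\|_Q^2+\alpha_\tau$ of a holomorphic frame $\sigma$ is holomorphic. Given two metrics, choose a third which agrees with each of them over some open subset of $U$. By analytic continuation, all three give the same connection. The case of general $U$ follows by restriction to discs.

For two coordinates $\tau,\upsilon$, one has $\partial_\upsilon a_\tau-\partial_\tau a_\upsilon+[a_\upsilon,a_\tau]=0$. With (\ref{eq:MC}), this gives $\partial_\upsilon\alpha_\tau-\partial_\tau\alpha_\upsilon=\frac i{2\pi}\int_\Sigma\tr(da_\upsilon\wedge da_\tau)$. By (\ref{eq:frame}), $da_\tau$ represents the derivative of the monodromy, up to sign. \hfill\qed\medskip

{\em Proof that Theorem \ref{thm:main} implies Theorem \ref{thm:conn}.} Let $V^\circ\subset\on{Conn}(P)$ be a smooth irreducible locally closed subvariety of dimension $N$, consisting of irreducible connections and quasifinite over $M_1$. By Zariski's main theorem, $V^\circ$ is open in a normal variety $V$ which is finite over $M_1$. A nonzero vector $\sigma\in\cL_P$ trivializes $\cL$ over $V^\circ$. We claim that the functions $s_j/\sigma^k$ are regular on $V$.

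It suffices to bound them along an arc $v(\tau)$ in $V$ such that $v(\tau)\in V^\circ$ for $\tau\neq0$. After a ramified base change, there is a family of flat bundles over the full disc which is isomorphic to $(P,v(\tau))$ over the punctured disc. On the punctured disc, use a metric on $E$ independent of $\tau$. Then $\|\sigma\|_Q$ is constant, and $\db a$, which is a mixed component of $\Theta$, vanishes. So $\sigma$ is horizontal for $\nabla^{\cL}$. This connection is holomorphic on the full disc, so $\sigma$ extends to a frame there. This proves the claim.

By (H4), $N$ of these functions are algebraically independent. So the points with monodromy in $\Lambda$ are Zariski dense in $V^\circ$. This settles the case of opers.

In the other case, $\dim\on{Conn}(P)=N+h^0(\on{ad}P)$. On the open set of irreducible connections, the fibres of the map to $M_1$ are orbits of $\on{Aut}P$, of dimension $h^0(\on{ad}P)$. So every nonempty Zariski open subset of $\on{Conn}(P)$ contains some $V^\circ$ as above. \hfill\qed\medskip

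\section{The construction of a potential on $\Lambda$}

\subsection{Forms on the space of metrics}

Let $\cP$ be the manifold of positive Hermitian $r\times r$ matrices $h$, and $\theta=h^{-1}dh$. Write $h=b^*b$, with $b$ upper triangular with positive diagonal. For a matrix-valued quantity $x$, we denote by $x_{jl}$ the entries of $bxb^{-1}$. These are its entries in the $h$-orthonormal basis adapted to the standard flag. In particular $\theta_{lj}=\bar\theta_{jl}$ and $\theta_{jj}=2\,d\log b_{jj}$. Set
$$\beta:=\sum_{j<l}\theta_{jl}\wedge\bar\theta_{jl}.$$
Let $w$ be the antidiagonal permutation matrix, and $\beta^w$ the pull-back of $\beta$ by $h\mapsto w^*hw$.

\begin{lemma}\label{lem:beta}
a) $d\beta=\frac13\tr\theta^3$.

b) $\beta^w-\beta=d\eta$, where $|\eta|\leq C|\theta|$ and $\eta$ is a finite sum of forms $\pm2i\log(1+|z|^2)\,d\arg z$. Here each $z:\cP\to\CC$ is smooth, semialgebraic, and bounded by a polynomial in $|h|,|h^{-1}|$.
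\end{lemma}

{\em Proof.} a) Set $\xi=db\,b^{-1}$. Then $b\theta b^{-1}=\xi+\xi^*$, $\beta=\tr(\xi\wedge\xi^*)$, $d\xi=\xi^2$ and $d\xi^*=-\xi^{*2}$. As $\xi$ is triangular, $\tr\xi^3=0$. So both sides equal $\tr(\xi^2\xi^*+\xi\xi^{*2})$.

b) The form $\beta^w$ is the analogue of $\beta$ for the opposite flag. One reaches this flag by successively exchanging two consecutive basis vectors. Such an exchange alters two vectors of the orthonormal basis by an element of $U(2)$, so it changes $\beta$ only through one term $\theta_{j,j+1}\wedge\bar\theta_{j,j+1}$. The corresponding $2\times2$ block of $\theta$ is the form $\theta$ of the induced metric on a subquotient of dimension $2$. We may therefore assume $r=2$. Rescaling $h$ does not affect $\beta$, so we may take
$$h=\begin{pmatrix}x&z\\ \bar z&y\end{pmatrix},\qquad xy=1+|z|^2 .$$
Then $\theta_{12}=dz-z\,d\log x$, so $\beta=dz\wedge d\bar z+d\log x\wedge(\bar z\,dz-z\,d\bar z)$. One gets $\beta^w$ by exchanging $x$ with $y$ and $z$ with $\bar z$. Therefore
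$$\beta^w-\beta=2i\,\frac{d|z|^2\wedge d\arg z}{1+|z|^2}=d\big(2i\log(1+|z|^2)\,d\arg z\big).$$
Finally, $|\theta|^2=2(|dz|^2-dx\,dy)\geq2|z|^2(d\arg z)^2$, and $\log(1+|z|^2)\leq|z|$. \hfill\qed\medskip

\subsection{The action on the cut curve}

Cut $\Sigma$ along $2g$ loops based at $x_0$. This gives a polygon $\Delta$ in the universal cover, one of whose vertices we also call $x_0$. A metric on the flat bundle $E_\rho$ is a map $h$ from the universal cover to $\cP$, such that $h(\gamma x)=m^*h(x)m$ with $m=\rho(\gamma)^{-1}$. We call it {\em normalized} if $h(x_0)=1$. Set
$$I(h):=\frac i{4\pi}\int_\Delta\big(\tr(\theta'\wedge\theta'')-\beta\big).$$

\begin{lemma}\label{lem:I}
If $|\theta|\leq C_0R$ and the Chern curvature of $h$ is bounded by $C_0$, then $I(h)=\cE(\theta')+O(R^{2-1/(2r)})$.
\end{lemma}

{\em Proof.} Let $\nu$ be the strictly lower triangular part of $(\theta'_{jl})$. Since $i\theta_{jl}\wedge\bar\theta_{jl}=|\theta'_{jl}|^2-|\theta'_{lj}|^2$, one has
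$$I(h)=\frac1{4\pi}\int_\Delta\Big(\sum_j|\theta'_{jj}|^2+2|\nu|^2\Big).$$
The first $l$ vectors of the flat frame span a holomorphic subbundle over $\Delta$. Its second fundamental form is the lower left block $\nu_{(l)}$ of $\nu$ with $l$ columns. The curvature formula for subbundles gives
$$2i\,\partial\db\log(b_{11}\cdots b_{ll})=|\nu_{(l)}|^2+O(1).$$
As $|d\log b_{jj}|\leq CR$, Stokes' formula on $\Delta$ gives $\int_\Delta|\nu|^2\leq CR$.

By Ostrowski's perturbation bound, the eigenvalues of $\theta'$ can be matched with those of the triangular matrix $\theta'-\nu$, up to $CR^{1-1/r}|\nu|^{1/r}$. So $\sum|\theta'_{jj}|^2$ and $\sum|\mu_j|^2$ differ by at most $CR^{2-1/r}|\nu|^{1/r}$. Integrate, using H\"older's inequality. \hfill\qed\medskip

\subsection{Parallel transport}

From now on $\Lambda$ is an algebraic Lagrangian, and $L$ is its normalization. Let $\tilde\Lambda\subset\tilde X$ be the closure of the preimage of the good part of $\Lambda$. It is irreducible, of dimension $N+\dim G$. Let $\hat\Lambda\to\tilde\Lambda$, $y\mapsto\rho_y$, be a $G$-equivariant resolution. Let $\bar\Lambda\supset\hat\Lambda$ be a smooth projective compactification with normal crossing boundary. Fix $y_0\in\hat\Lambda$ and $0\neq\sigma_0\in\cL_{y_0}$.

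The sets $\{|\rho_y|\leq Y\}\subset\hat\Lambda$ are compact and form a semialgebraic family. For large $Y$, each of them lies in a single connected component of $\{|\rho_y|\leq Y^C\}$. Fix $C_0$. By Hardt triviality, each $y$ with $|\rho_y|\leq e^{C_0R}$ is joined to $y_0$ by a semialgebraic path along which $|\rho|\leq e^{CR}$, and whose complexity is bounded independently of $y$ and $R$. We call such paths {\em tame}.

\begin{proposition}\label{prop:transport}
Let $\sigma\in\cL_y$ be the parallel transport of $\sigma_0$ for $\nabla^{\cL}$ along a tame path. If $h$ is a normalized metric on $E_{\rho_y}$ with $|\theta|\leq C_0R$, then
$$-\log\|\sigma\|^2_Q=I(h)+O(R).$$
\end{proposition}

{\em Proof.} {\em Step 1: subdivision of the path.} Every $m\in GL_r$ can be written
\begin{equation}\label{eq:fact}
m=m_1wm_2wm_3,\qquad m_1,m_2,m_3\text{ upper triangular}.
\end{equation}
Indeed, choose $m'$ such that $m'$ and $mm'^{-1}$ lie in the big Bruhat cell. The same $m'$ works near $m$, so the factors can be taken locally bounded. Hence they can be chosen as semialgebraic functions of $m$, with the $m_i^{\pm1}$ bounded by a polynomial in $|m|,|m^{-1}|$.

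Apply this to the $2g$ matrices which pair the sides of $\Delta$. By Puiseux expansion, the path splits into a bounded number of arcs with the following property. Each arc is the restriction to $[0,1]$ of a holomorphic map of a variable $\tau$, along which the factorizations (\ref{eq:fact}) are holomorphic. On $[0,1]$, the factors and their inverses are bounded by $e^{CR}$.

At each subdivision point, choose a normalized metric with $|\theta|\leq CR$, as follows. Fix a compactly supported smooth $\phi\geq0$ on the universal cover, with $\sum_\gamma\phi(\gamma^{-1}x)=1$ and $\phi(x_0)=1$. Let $h(x)$ be the centre of mass of the points $(\rho(\gamma)^{-1})^*\rho(\gamma)^{-1}$, with weights $\phi(\gamma^{-1}x)$. The points involved are at mutual distance $O(R)$, and $\cP$ is nonpositively curved, so $|\theta|\leq CR$. At $y$ use the given metric, and at $y_0$ a fixed one. Along each arc, interpolate by an arbitrary smooth family of normalized metrics.

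Let $t=\on{Re}\tau$. A horizontal section satisfies $-\frac d{dt}\log\|\sigma\|_Q^2=2\on{Re}\alpha_\tau$. So it suffices to prove, on each arc,
\begin{equation}\label{eq:goal}
\int_0^1\Big(2\on{Re}\alpha_\tau-\frac{dI}{dt}\Big)dt=O(R).
\end{equation}

{\em Step 2: reduction to the boundary of $\Delta$.} Let $J:=\frac i{4\pi}\int_\Delta\tr(\theta'\wedge\theta'')$. By (\ref{eq:MC}) and Stokes' formula,
$$\alpha_\tau=\partial_\tau J+\frac i{4\pi}\int_\Delta\tr(\theta\wedge da)=\partial_\tau J-\frac i{4\pi}\int_\Delta\tr(\theta^2a)-\frac i{4\pi}\int_{\partial\Delta}\tr(\theta a).$$
Let $a^\dagger$ be the $h$-adjoint of $a$, so that $a+a^\dagger=h^{-1}\partial_th$. Pull $\beta$ back to $\Delta\times[0,1]$, and let $\iota_t$ be contraction with $\partial_t$. By Lemma \ref{lem:beta} a), $\tr(\theta^2(a+a^\dagger))=\partial_t\beta-d\iota_t\beta$ on $\Delta$. Therefore
$$2\on{Re}\alpha_\tau-\frac{dI}{dt}=\frac i{4\pi}\int_{\partial\Delta}\mu,\qquad\text{where }\mu:=\iota_t\beta-\tr\big(\theta(a-a^\dagger)\big).$$
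One has $\iota_t\beta=2i\on{Im}\sum_{j<l}(a_{jl}+\bar a_{lj})\bar\theta_{jl}$. The entries of $a$ above the diagonal cancel in $\mu$, leaving
\begin{equation}\label{eq:mu}
\mu=-4i\on{Im}\sum_{j<l}\theta_{jl}a_{lj}-2i\sum_j\theta_{jj}\on{Im}a_{jj}.
\end{equation}

{\em Step 3: pairs of sides.} A pair of sides contributes $\pm\int_s(\mu(m^*hm)-\mu(h))$, where $s$ is one of the two sides. Apply the five factors of (\ref{eq:fact}) one at a time. At the endpoints of $s$, the intermediate values of $h$ are determined by $\rho$ and the $m_i$, because $h$ is normalized. Along the arc they are thus semialgebraic of bounded complexity, and $|h^{\pm1}|\leq e^{CR}$.

Consider an upper triangular factor, with diagonal entries $d_1,\ldots,d_r$. It preserves the flag. By (\ref{eq:frame}), it adds to $(a_{jl})$ an upper triangular matrix with diagonal $\partial_\tau\log d_j$. By (\ref{eq:mu}), it changes $\int_s\mu$ by
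$$-4i\sum_j\big[\log b_{jj}\big]_{\partial s}\,\frac d{dt}\arg d_j .$$
The brackets are $O(R)$. The total variation of $\arg d_j$ is bounded, since $d_j$ has bounded complexity. So the integral over $t$ is $O(R)$.

Consider a factor $w$. It does not change $\tr(\theta(a-a^\dagger))$, so it changes $\mu$ by $\iota_td\eta$. Its contribution is, up to sign, the integral of $\eta$ over the boundary of $s\times[0,1]$. On $s\times\{0,1\}$ this is $O(R)$, as $|\eta|\leq C|\theta|$. On $\partial s\times[0,1]$, one has $\log(1+|z|^2)=O(R)$, and $\arg z$ has bounded total variation. This proves (\ref{eq:goal}). \hfill\qed\medskip

\subsection{The potential}

Fix a resolution $\hat T\to T$ and a smooth normalized metric on the universal vector bundle over $\Sigma\times\hat T$. Let $\partial_h$ be the $(1,0)$-part of the Chern connection. Then $\varphi:=D-\lambda\partial_h$ depends smoothly on the point of $\hat T$, and is the Higgs field when $\lambda=0$. If $j_R(\rho)$ lies in a fixed compact subset of $T$, we obtain a metric on $E_\rho$ with bounded curvature, such that
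\begin{equation}\label{eq:phi}
\theta'=-R\varphi,\qquad\varphi\text{ bounded in every }C^l\text{ norm}.
\end{equation}
In particular $|\rho|\leq e^{CR}$.

\begin{proposition}\label{prop:pot}
There are continuous functions $f_R$ on $L$ with the following properties.

a) Where $s_i\circ j_R\neq0$, the function $f_R-\frac1k\log\sum_l|s_l/s_i|^2\circ j_R$ is pluriharmonic. In particular $dd^cf_R=j_R^*\omega$.

b) Let $\cK\subset M$ be compact. If $j_R(y)\in\cK$, there is $x\in M_0$ such that
$$\on{dist}(j_R(y),x)\leq CR^{-c},\qquad|R^{-2}f_R(y)-e(\chi(x))|\leq CR^{-c}.$$
\end{proposition}

{\em Proof.} As $\Lambda$ is Lagrangian, $\nabla^{\cL}$ is flat on $\hat\Lambda$. The logarithm of the modulus of its holonomy is a class in $H^1(\hat\Lambda,\mathbb R)$. Any such class is the real part of a closed logarithmic $1$-form $\xi$ on $\bar\Lambda$ (\cite{De}). So there is a flat Hermitian metric $\|\cdot\|_0$ on $\cL$ such that the transport $\sigma$ of $\sigma_0$ along any path satisfies $\log\|\sigma\|_0=\on{Re}\int\xi$.

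Locally on $\bar\Lambda$, the form $\xi$ is a combination of the $d\log z_i$, where the $z_i$ define the boundary, plus the differential of a holomorphic function. Along a tame path, $|z_i|\geq e^{-CR}$ and $\arg z_i$ has bounded variation. So $\log\|\sigma\|_0=O(R)$ for such paths.

The metric $\|\cdot\|_0$ is $G$-invariant. Indeed, $G$ preserves $\nabla^{\cL}$. It preserves $\xi$, because logarithmic forms inject into cohomology. So it multiplies $\|\cdot\|_0$ by a character, which is trivial.

Set $f_R:=\frac1k\log\sum_l\|s_l\circ j_R\|_0^2$ on $\hat\Lambda$. The function in a) is $\frac1k\log\|s_i\circ j_R\|_0^2$, which is pluriharmonic and invariant. It is constant on the compact connected fibres of the map from $\hat\Lambda$ to the normalization of $\tilde\Lambda$. The quotient of this normalization by $G$ is $L$, so the function descends continuously to $L$. It remains pluriharmonic, since discs in $L$ lift locally after ramified base change. This proves a).

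By continuity, and after enlarging $\cK$, it suffices to prove b) for general $y$. Lift $j_R(y)$ to a point $t$ of a fixed compact subset of $\hat T$, and use the metric (\ref{eq:phi}). The function $\log\sum\|s_l\|_Q^2$ is continuous on $\hat T$. So Proposition \ref{prop:transport} and Lemma \ref{lem:I} give
$$f_R(y)=\log\|\sigma\|_0^2-\log\|\sigma\|_Q^2+O(1)=R^2\cE(\varphi_t)+O(R^{2-1/(2r)}).$$
By the \L ojasiewicz inequality, $t$ is within $CR^{-c}$ of a point $t'$ with $\lambda(t')=0$. Eigenvalues are H\"older continuous, so the image $x$ of $t'$ satisfies b), with a smaller $c$. \hfill\qed\medskip

\section{The behaviour of $\Lambda$ at infinity}

Let $\Lambda_\infty\subset M_0$ be the set of limits of sequences $j_{R_n}(y_n)$, where $y_n\in\Lambda$ and $R_n\to\infty$. We will prove:

\begin{proposition}\label{prop:dense}
The set $\chi(\Lambda_\infty)$ is Zariski dense in $B$.
\end{proposition}

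The proof compares two estimates of the volume of $j_R(\Lambda)$.

\begin{lemma}\label{lem:cond}
Let $\cK\subset T$ be compact. There is $C_1$ such that $\on{dist}(j_R(\rho),j_R(\rho'))\to0$ as $R\to\infty$, uniformly for $\rho,\rho'\in\tilde X$ with $j_R(\rho)\in\cK$ and $|\rho'-\rho|\leq e^{-C_1R}$.
\end{lemma}

{\em Proof.} By (\ref{eq:phi}) and Gronwall's lemma, the flat frame of $E_\rho$ and its inverse have $C^l$ norms at most $C_lR^le^{CR}$ near $\Delta$, with $C$ independent of $l$. With $\phi$ as in Proposition \ref{prop:transport}, the matrix $\sum_\gamma\phi(\gamma^{-1}x)\rho'(\gamma)\rho(\gamma)^{-1}$ defines a smooth map $E_\rho\to E_{\rho'}$ which preserves the frames at $x_0$. It differs from $1$ by $O(e^{CR}|\rho'-\rho|)$ in each $C^l$ norm. For large $C_1$ it is therefore an isomorphism, under which the two flat connections differ by $o(1)$ in every $C^l$ norm. Smooth convergence of the operators $(\db,D)$ implies convergence in $T$ (\cite{Si1}, I, \S5). \hfill\qed\medskip

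\begin{lemma}\label{lem:upper}
For $\cK\subset M$ compact, $\int_{L\cap j_R^{-1}(\cK)}j_R^*\omega^N=O(R^N)$. If $\chi(\Lambda_\infty)$ is not Zariski dense, this integral is $o(R^N)$.
\end{lemma}

{\em Proof.} Set $d:=N+\dim G$. The general fibres of $j_R(\tilde\Lambda)\to j_R(\Lambda)$ over $\cK$ are closed orbits of dimension $\dim G$ which meet a fixed compact subset of $T$. By Lelong's inequality, each has volume at least $c$ in a fixed neighbourhood of this subset. By Fubini's theorem, it suffices to prove the same estimates for the $2d$-dimensional volume of $j_R(\tilde\Lambda)$ near each point of $T_0$. Embed an affine neighbourhood of this point as a closed subvariety of an affine space, with Euclidean form $\kappa$. Let $U_1\Subset U_2\Subset U_3$ be balls centred at the point.

{\em Step 1: moving $\tilde\Lambda$.} Choose polynomials $F=(F_1,\ldots,F_N)$ vanishing on $\tilde\Lambda$, and $z=(z_1,\ldots,z_d)$, such that $(z,F):\tilde X\to\CC^{d+N}$ is \'etale at the general point of $\tilde\Lambda$. Let $S\subset\bar\Lambda$ be a proper closed subvariety, containing the boundary, such that $\bar\Lambda-S$ embeds in the \'etale locus. Let $\Omega:=\hat\Lambda\cap j_R^{-1}(U_1)$.

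By Lemma \ref{lem:cond} and the \L ojasiewicz inequality, $j_R$ maps the ball of radius $e^{-C_2R}$ around any point of $\Omega$ into $U_2$. By Cauchy's estimate, its differential on $\Omega$ is $O(e^{C_2R})$. The $e^{-C_3R}$-neighbourhood of $S$ has volume $O(e^{-2C_3R})$. So for large $C_3$, it contributes at most $1$ to the volume of $j_R(\Omega)$. Let $\Omega'$ be the rest of $\Omega$.

By semialgebraicity, there are $C_5>C_4>C_1$ with the following property. For $\rho\in\Omega'$, the map $(z,F)$ is injective on the ball of radius $e^{-C_4R}$ around $\rho$ in $\tilde X$. It has a holomorphic inverse, with values in this ball, on the ball of radius e$^{-C_5R}$ around $(z(\rho),0)$.

For $\varepsilon\in\CC^N$ with $|\varepsilon|=e^{-AR}$, let $\iota_\varepsilon(\rho)$ be the point with coordinates $(z(\rho),\varepsilon)$. By Cauchy's estimates, $\iota_\varepsilon-\on{id}$ and $j_R\iota_\varepsilon-j_R$ are $O(e^{(C-A)R})$, together with their first derivatives in $z$; here $C$ is independent of $A$. For large $A$, the map $\iota_\varepsilon$ is therefore injective: two points with the same image lie in one of the above balls and have the same coordinates. The derivatives of $j_R$ in $z$, and the volume of $\Omega'$ in the coordinates $z$, are at most $e^{CR}$. So we may fix $A$ such that $Y_\varepsilon:=j_R\iota_\varepsilon(\Omega')$ satisfies
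\begin{equation}\label{eq:move}
\on{vol}(j_R(\tilde\Lambda)\cap U_1)\leq2+\on{vol}(Y_\varepsilon).
\end{equation}
Moreover $Y_\varepsilon$ lies within $o(1)$ of $j_R(\tilde\Lambda)\cap U_1$.

{\em Step 2: averaging over $\varepsilon$.} View $F$ as a holomorphic map on $T_{1/R}$, and set $v:=\log\max(|F|^2,e^{-2AR})$. Then $|v|\leq CR$ on $U_3$. Where $F$ is a submersion, $(dd^cv)^N$ is the average of the currents $[F=\varepsilon]$ over the sphere $|\varepsilon|=e^{-AR}$. Let $u\leq0$ be a continuous plurisubharmonic function on $U_3$, equal to $-1$ on all the $Y_\varepsilon$. The average of $\on{vol}(Y_\varepsilon)$ is at most a constant times
\begin{equation}\label{eq:CLN}
\int_{T_{1/R}\cap U_2}|u|\,(dd^cv)^N\wedge\kappa^d\leq CR^N\int_{T_{1/R}\cap U_3}|u|\,\kappa^{N+d}.
\end{equation}
This is the Chern--Levine--Nirenberg inequality, with $C$ independent of $u$. We recall its proof. Normalize $v$ so that $-2\leq v\leq-1$. Replace it by $v'=\max(v,\psi)$, where $\psi$ is a large multiple of a quadratic defining function of the outer ball; this does not change $v$ on the inner ball. For a closed positive current $\Xi$,
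$$\int|u|\,dd^c(v'-\psi)\wedge\Xi=-\int(v'-\psi)\,dd^cu\wedge\Xi\leq0 .$$
Applying this $N$ times on nested balls gives (\ref{eq:CLN}).

As $\lambda\to0$, the currents $[T_\lambda]$ converge to integration over a cycle of dimension $N+d$ in $T_0$. Taking $u=-1$ gives the first assertion.

Now let $Q\neq0$ be a polynomial vanishing on $\chi(\Lambda_\infty)$. Extend its pull-back to $T_0$ to a polynomial on the ambient space, scaled so that $|Q|\leq1$ near $\bar U_3$. Then $Q\to0$ uniformly on the $Y_\varepsilon$. So for any $\delta>0$, we may take $u=\max(\delta\log|Q|,-1)$ once $R$ is large. By (H2), $Q$ vanishes on no component of the limit cycle. Hence the upper limit of the last integral in (\ref{eq:CLN}) tends to $0$ with $\delta$. With (\ref{eq:move}), this gives the second assertion. \hfill\qed\medskip

{\em Proof of Proposition \ref{prop:dense}.} Let $\cK$ be a compact neighbourhood of $\chi^{-1}(0)$ in $M$. Let $\Omega_R\subset L$ be the preimage of its interior under $j_R$; it is relatively compact. By Proposition \ref{prop:pot} b), there is $c_0>0$ such that $f_R>3c_0R^2$ on $\partial\Omega_R$. There is also a compact neighbourhood $\cK'\subset\on{int}\cK$ of $\chi^{-1}(0)$ such that $f_R<c_0R^2$ on $j_R^{-1}(\cK')$. By (H2) and Baire's theorem, some nonempty open set $W\subset L$ satisfies $j_R(W)\subset\cK'$ for all large $R$.

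Embed $L$ in an affine space and set $\ell(y):=\log(1+|y|^2)$. Then $\ell\leq CR$ on $\Omega_R$. The function $f'_R:=c_0R^2+c_0R\ell/C$ is smaller than $f_R$ on $\partial\Omega_R$, and larger on $W$. By Stokes' formula,
$$\int_{\Omega_R}(dd^cf_R)^N=\int_{\Omega_R}\big(dd^c\max(f_R,f'_R)\big)^N\geq\int_W(dd^cf'_R)^N\geq cR^N .$$
So the second case of Lemma \ref{lem:upper} does not occur. \hfill\qed\medskip

\section{The proof of Theorem \ref{thm:main}}

Let $V$ be as in the theorem, and let $V'\subset V$ be a proper closed subvariety.

\begin{lemma}\label{lem:V}
For $b$ in a dense Zariski open subset of $B^\circ$, there are a ball $\Pi$ around $b$ and holomorphic maps $v_R:\Pi\to V-V'$, such that $j_R\circ v_R$ converges uniformly to a section of $\chi$ as $R\to\infty$.
\end{lemma}

{\em Proof.} The $\CC^\times$-action gives a finite morphism $V\times\CC^\times\to M-M_0$. Let $\cV$ be the normalization of $M$ in $V\times\CC^\times$. It is finite over $M$ and carries a $\CC^\times$-action. Let $\cV_0\subset\cV$ be the subscheme $\lambda=0$. By (H2), it is nonempty and proper over $B$. So $\Gamma(\cV_0,\mathcal O)$ is a finite graded $\CC[B]$-module. Let $d_0$ be the dimension of its support.

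Let $\mathcal F_m$ be the space of regular functions $\psi$ on $V$ such that $\lambda^m\psi$ is regular on $\cV$. This is an increasing, multiplicative, exhaustive and separated filtration. Restriction to $\cV_0$ embeds $\mathcal F_m/\mathcal F_{m-1}$ in the part of degree $m$ of $\Gamma(\cV_0,\mathcal O)$. So $\dim\mathcal F_m=O(m^{d_0})$. On the other hand, some $\mathcal F_{m_0}$ contains $N$ algebraically independent functions, so $\dim\mathcal F_m\geq cm^N$. Hence $d_0=N$, and some component of $\cV_0$ dominates $B$.

Take a general point of this component. There $\cV$ is smooth, with coordinates $(\tau,p)$ such that $\lambda$ is a power $\tau^l$ and $p=\chi$ on $\tau=0$. This point is not in the closure of $V'\times\CC^\times$, which meets $\cV_0$ in dimension less than $N$. Define $v_R$ by restriction to $\tau=R^{-1/l}$. \hfill\qed\medskip

The next statement is proved in Section 8. Let $\mathbb B$ be the unit ball of $\CC^N$.

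\begin{proposition}\label{prop:local}
Let $\Pi\subset\CC^N$ be a ball centred at $0$, let $e$ be a smooth strictly plurisubharmonic function on $\Pi$, and let $R_n\to\infty$. Let $Z_n$ be reduced complex spaces of pure dimension $N$, with finite proper holomorphic maps $(q,p):Z_n\to\mathbb B\times\Pi$. Assume that:

$\bullet$ $\int_{Z_n}(dd^c|q|^2)^N\leq R_n^C$;

$\bullet$ there are pluriharmonic functions $u_n$ on $Z_n$ with $|u_n-e(p)|\leq R_n^{-c}$;

$\bullet$ there are points $z_n\in Z_n$ with $(q,p)(z_n)\to(0,0)$.

\noindent Then for any $|q_*|<1/8$ and large $n$, there are $z'_n\in Z_n$ with $q(z'_n)=q_*$ and $p(z'_n)\to0$.
\end{proposition}

{\em End of proof of Theorem \ref{thm:main}.} By Proposition \ref{prop:dense}, there is $x\in\Lambda_\infty$ such that $b:=\chi(x)$ is as in Lemma \ref{lem:V}. Fix $R_n\to\infty$ such that $\on{dist}(x,j_{R_n}(\Lambda))\to0$. Let $H$ be the set of all points of $\chi^{-1}(b)$ with this property. It is closed and nonempty.

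Let $x'\in H$. By (H3), there are coordinates $(\lambda,q,p)$ on $M$, centred at $x'$, with $p=\chi-b$ on $M_0$. We may assume that some $s_i$ does not vanish on the chart and, after rescaling $q$, that $(q,p)$ ranges over $\mathbb B\times\Pi$. Let $Z_n\subset L$ be the preimage of the chart under $j_{R_n}$. The hypotheses of Proposition \ref{prop:local} hold for the function $e(b+p)$, which is strictly plurisubharmonic by Lemma \ref{lem:e}. The first follows from Lemma \ref{lem:upper}. The second follows from Proposition \ref{prop:pot} b), with $u_n$ equal to $R_n^{-2}$ times the function in a). So $H$ contains a neighbourhood of $x'$ in the fibre. As the fibre is connected, $H=\chi^{-1}(b)$.

Now let $x'$ be the value at $b$ of the section of Lemma \ref{lem:V}, and choose $q$ vanishing on this section. In a smaller chart, the image of $j_{R_n}\circ v_{R_n}$ is a graph $q=q_n(p)$, with $q_n\to0$. Apply Proposition \ref{prop:local} with $q-q_n(p)$ in place of $q$, and with $q_*=0$. For large $n$, this graph meets $j_{R_n}(\Lambda)$. So some point of $V-V'$ has monodromy in $\Lambda$. \hfill\qed\medskip

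\section{Postponed proof: a local intersection result}

We prove Proposition \ref{prop:local}. We drop the index $n$, which is assumed large, and set $\eta:=R^{-c}$. Shrink $\Pi$ to a ball of small radius $\varrho$. For $p_1\in\Pi$, subtract from $u+\eta$ the pluriharmonic part of the second order Taylor polynomial of $e$ at $p_1$, and multiply by a fixed constant. This gives pluriharmonic functions $w_{p_1}$ on $Z$ such that
\begin{equation}\label{eq:w}
|p-p_1|^2\leq w_{p_1}\leq C(|p-p_1|^2+\eta).
\end{equation}

\subsection{Counting the points of a fibre}

The fibres of $q$ are discrete on $\{|p|<\varrho/2\}$. Indeed, let $Y$ be an irreducible component of a fibre, through a point $z$ of this set. By (\ref{eq:w}), $w_{p(z)}$ attains its minimum on $Y$, so it is constant. Then $Y$ is compact, hence a point.

The function $\Phi:=\max(0,\varrho^2/8+|p|^2-2w_0)$ is plurisubharmonic on $Z$, and vanishes for $|p|^2\geq\varrho^2/8$. Its sum over the fibres of $q$, with multiplicities, is therefore a continuous plurisubharmonic function $\Psi\geq0$ on $\mathbb B$. Its integral is $O(R^C)$, so $\Psi=O(R^C)$ on $|q|\leq3/4$ by the mean value inequality.

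Fix $\varepsilon>0$ so small that $\Phi\geq\varrho^2/16$ for $|p|\leq3\varepsilon$. Let $D$ be a sufficiently large fixed power of $R$. Over $|q|\leq3/4$, one then has $\Psi\leq D$, and each fibre has at most $D$ points with $|p|\leq3\varepsilon$.

Choose $a\in\CC^N$ with $|a|=1/2$, such that $q(z_n)$ lies on the line $q_*+\CC a$. Let $\Gamma$ be the normalization of the curve
$$\{z\in Z\ |\ q(z)=q_*+\zeta a,\ |\zeta|<5/4,\ |p(z)|<3\varepsilon\}.$$
The map $(\zeta,p)$ is proper from $\Gamma$ to the product of the disc and the ball. As $\varepsilon$ is arbitrarily small, it suffices to show that $\zeta$ has a zero on $\Gamma$.

Assume that it has none, so that $\ell:=-\log|\zeta|$ is harmonic on $\Gamma$. On $\Gamma$ one has $dd^c\Phi=dd^c|p|^2$. Jensen's formula for $\Psi$ on the disc $|\zeta|\leq1$ therefore gives
\begin{equation}\label{eq:area}
\int_{\Gamma\cap\{\ell>0\}}\ell\,dd^c|p|^2\leq CD .
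\end{equation}

\subsection{The growth of $\ell$}

For $\varepsilon/2\leq s\leq\varepsilon$, let $m(s)$ be the maximum of $\ell$ on the compact set $\{\ell\geq0,\ |p|\leq s\}$. The point $z_n$ shows that $m(\varepsilon/2)\geq\log2$. Let $m(s)$ be attained at $z$, and let $s+\delta\leq\varepsilon$. On the set $\{\ell\geq0,\ |p-p(z)|\leq\delta\}$, one has
$$\ell\leq m(s+\delta)\,\delta^{-2}\,w_{p(z)} .$$
Indeed, this holds on its boundary by (\ref{eq:w}), and both sides are harmonic. Evaluating at $z$ gives $m(s)\leq C\eta\delta^{-2}m(s+\delta)$.

Iterate this $K$ times with $\delta=\varepsilon/(2K)$, where $K$ is independent of $n$. Then $m(\varepsilon)\geq c_K\eta^{-K}$. For large $K$, we obtain a point $z_1\in\Gamma$ with $|p(z_1)|\leq\varepsilon$ and $\ell(z_1)\geq D^4$.

\subsection{Length and area}

We measure lengths and areas on $\Gamma$ through the map $p$. By (\ref{eq:area}),
\begin{equation}\label{eq:small}
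\on{area}\{\ell\geq D^4/2\}\leq CD^{-3}.
\end{equation}
The region $\{D^4/2<\ell<D^4\}$ has measure at most $\pi D^5$ in the coordinate $\log\zeta$. By the Cauchy--Schwarz inequality, $\int_{D^4/2}^{D^4}\on{length}\{\ell=t\}\,dt\leq CD$. So for some regular value $t\in(D^4/2,D^4)$, the curve $\{\ell=t\}$ has length at most $CD^{-3}$. Those of its components which meet $\{|p|\leq5\varepsilon/2\}$ are therefore compact. Each of them covers the circle $|\zeta|=e^{-t}$, so there are at most $D$ of them.

Let $\Gamma_t$ be the component of $\{\ell>t\}$ which contains $z_1$. By the maximum principle, it is not relatively compact in $\Gamma$. So $|p|$ takes every value in $[\varepsilon,2\varepsilon]$ on $\Gamma_t$. Set $\delta:=\varepsilon/(8D)$. The numbers within $\delta$ of a value of $|p|$ on one of the above compact curves form a set of measure at most $D(2\delta+CD^{-3})<\varepsilon$. Hence there is $z_2\in\Gamma_t$, with $|p(z_2)|\in[\varepsilon,2\varepsilon]$, such that the ball $O$ of radius $\delta$ around $p(z_2)$ does not meet $p(\{\ell=t\})$.

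The map $p:\Gamma_t\cap p^{-1}(O)\to O$ is then proper, and is nonconstant on each component. Its image is an analytic curve through the centre of $O$. By Lelong's inequality, its area is at least $\pi\delta^2=\pi\varepsilon^2/(64D^2)$. This contradicts (\ref{eq:small}) for large $n$. \hfill\qed

\end{document}
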